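# Laplacian algebras on arbitrary closed manifolds, and their determination by the quotient metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mendes and Radeschi proved that manifold submetries of a round sphere correspond to maximal Laplacian algebras of polynomials. The most general known form of this theorem, due to Lin, Mendes and Radeschi, concerns compact homogeneous spaces. We prove the correspondence, for submetries with basic mean curvature, on every closed Riemannian manifold. We also prove that the algebra attached to a manifold submetry depends only on the quotient metric space. In particular, isometries between orbit spaces are smooth, which answers a question of Alexandrino and Lytchak.

## 1. Introduction

Ambient manifolds are smooth, complete and connected, except that we allow the sphere $S^0$. Algebras are real and contain the constants. We write $\Delta=\operatorname{div}\nabla$ and
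$$\Gamma(f,g)=\langle\nabla f,\nabla g\rangle=\tfrac12\big(\Delta(fg)-f\Delta g-g\Delta f\big).$$

A *submetry* $\sigma:M\to X$ maps closed balls onto closed balls of the same radius. It is a *manifold submetry* if each fiber is a smooth embedded submanifold whose components have equal dimension. Examples are quotients by closed groups of isometries and by singular Riemannian foliations with closed leaves.

A function is *basic* if it is constant on the fibers. Let $C^\infty(\sigma)$ be the algebra of smooth basic functions, which we also regard as functions on $X$. Let $H_p$ be the trace of the second fundamental form of the fiber through $p$. We say that $\sigma$ has *basic mean curvature* if $d_p\sigma(H_p)=d_q\sigma(H_q)$ whenever $p,q$ lie in the same fiber of maximal dimension.

A manifold submetry $\sigma:S(V)\to X$ of a unit sphere extends to a map from $V$ to the Euclidean cone $CX$. We write $\mathcal B(\sigma)$ for the graded algebra of basic polynomials on $V$.

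### Known results

Building on [LR], Mendes and Radeschi [MR20] proved that $\sigma\mapsto\mathcal B(\sigma)$ is a bijection from manifold submetries of $S(V)$ to maximal subalgebras of $\mathbb R[V]$ that contain $|v|^2$ and are preserved by $\Delta$. Here submetries with the same fibers are identified. They later showed that maximality is automatic [MR23].

On a compact homogeneous space $M$, the eigenfunctions of $\Delta$ span a finitely generated algebra $\mathbb R[M]$. Lin, Mendes and Radeschi [LMR] proved that its $\Delta$-invariant subalgebras correspond bijectively to manifold submetries with basic mean curvature. They also showed that finitely many eigenfunctions separate the fibers. The mean curvature condition is automatic on spheres [MR20] and on normal homogeneous spaces [LMR]. These proofs use the Noetherian algebra $\mathbb R[M]$. On a general closed manifold, the span of the eigenfunctions need not be an algebra.

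These theorems compare submetries of one fixed manifold. Alexandrino and Lytchak [AL, Question 1.1] asked whether the metric of a quotient determines its algebra of smooth functions. They proved this for infinitesimally polar foliations. Alexandrino and Radeschi [AR] proved that an isometry between leaf spaces is always $C^1$, and is smooth if it preserves the codimensions of the leaves or if the leaf space has no boundary. To my knowledge the general case was open, even for representations of compact groups.

### New results

**Definition.** A *Laplacian algebra* on a closed Riemannian manifold $M$ is a subalgebra $A\subset C^\infty(M)$ with $(1-\Delta)A=A$. Its *level sets* are the classes of the relation "$a(p)=a(q)$ for all $a\in A$".

For algebras consisting of finite sums of eigenfunctions, this is equivalent to the earlier condition $\Delta A\subset A$. In general that condition is too weak. The smooth functions that are constant outside a small ball form a closed $\Delta$-invariant algebra, and one of its level sets has a boundary.

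**Theorem A.** *Let $M$ be any closed Riemannian manifold.*

1. *The level sets of a Laplacian algebra $A$ are the fibers of a manifold submetry $\sigma$ with basic mean curvature. The $C^\infty$-closure of $A$ is $C^\infty(\sigma)$.*
2. *If $\sigma$ is a manifold submetry of $M$ with basic mean curvature, then $C^\infty(\sigma)$ is a closed Laplacian algebra whose level sets are the fibers of $\sigma$.*
3. *For such $\sigma$ there are finitely many basic eigenfunctions $e_1,\dots,e_N$ with*
$$C^\infty(\sigma)=\{\Phi(e_1,\dots,e_N):\Phi\in C^\infty(\mathbb R^N)\}.$$

*In particular, closed Laplacian algebras on $M$ correspond bijectively to manifold submetries of $M$ with basic mean curvature.*

**Theorem B.** *Let $\sigma:M\to X$ and $\sigma':M'\to X$ be manifold submetries from complete Riemannian manifolds onto the same metric space.*

1. *$C^\infty(\sigma)=C^\infty(\sigma')$ as algebras of functions on $X$.*
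2. *If $M$ and $M'$ are unit spheres, then $\mathcal B(\sigma)=\mathcal B(\sigma')$ as graded algebras of functions on $CX$.*

Theorem B has no hypothesis on mean curvature, codimension or boundary. Part 1 answers the question of Alexandrino and Lytchak affirmatively. By part 2, for orthogonal representations of compact groups, every isometry $S(V)/G\to S(V')/G'$ induces a graded isomorphism $\mathbb R[V']^{G'}\to\mathbb R[V]^G$.

The two theorems extend the correspondence to maps between quotients of different manifolds.

**Corollary C.** *Let $\sigma:M\to X$ and $\sigma':M'\to X'$ be manifold submetries of closed manifolds, with basic mean curvature. Pullback is a bijection from isometries $X\to X'$ to $\Gamma$-preserving algebra isomorphisms $C^\infty(\sigma')\to C^\infty(\sigma)$.*

Section 8 recovers the earlier correspondences from Theorem A. It also answers a finite generation question from [LMR].

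## 2. Results used

Let $\sigma:M\to X$ be a manifold submetry with $m=\dim X\ge1$. Fix $x\in X$, put $L=\sigma^{-1}(x)$, and let $\nu_p$ be the normal space of $L$ at $p\in L$. The space $X$ is locally an Alexandrov space. Its tangent cone $T_xX$ is the cone over the space of directions $\Sigma_x$, which has dimension $m-1$. Points with $T_xX\cong\mathbb R^m$ are dense [BGP].

**(F1)** The map $\sigma_p=d_p\sigma|_{\nu_p}:\nu_p\to T_xX$ is a submetry. It is the cone over a manifold submetry $S(\nu_p)\to\Sigma_x$ [MR20, §3.2].

**(F2)** Let $\sigma':M'\to X$ be a manifold submetry, possibly equal to $\sigma$, and let $\sigma'(q)=x$. If $\sigma_p(v)=\sigma'_q(w)$, then
$$\sigma(\exp_p tv)=\sigma'(\exp_q tw)\qquad\text{for all }t\in\mathbb R.$$
See [KL, Proposition 12.7] or [MR20, Lemma 12 and Proposition 14]. Thus $\exp_x(\sigma_pv):=\sigma(\exp_pv)$ defines a map $\exp_x:T_xX\to X$ that is independent of $\sigma$ and $p$.

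**(F3)** For small $\varepsilon$, the map $\exp_x$ is a bijection from the $\varepsilon$-ball of $T_xX$ onto $B_\varepsilon(x)$. Every sufficiently short $v\in\nu_p$ extends to a smooth normal field $v(q)$ on a neighborhood of $p$ in $L$, with $\sigma_q(v(q))=\sigma_p(v)$.

The first assertion of (F3) holds because short normal geodesics minimize the distance to $L$ and geodesics in $X$ do not branch. For the second, the foot-point projection to $L$ restricts to a submersion on each nearby fiber [MR20, Lemma 45]. Take a local section through $\exp_pv$ and use the injectivity of $\exp_x$.

**(F4)** If $M=S(V)$, then $\mathcal B(\sigma)$ is finitely generated and separates the fibers. Averaging over the fibers sends a polynomial to a basic polynomial of no larger degree [MR20, Proposition 18 and its proof].

We also use two analytic theorems.

**Tougeron [T].** If $\rho:\mathbb R^n\to\mathbb R^k$ is a proper polynomial map, then $\rho^*C^\infty(\mathbb R^k)$ is closed in $C^\infty(\mathbb R^n)$.

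**Varadhan** (see [Hs, Chapter 5]). The heat kernel $k_t$ of $e^{t\Delta}$ on a closed manifold satisfies $-4t\log k_t(y,z)\to d(y,z)^2$ uniformly as $t\to0$.

## 3. A criterion for polynomiality

The following lemma is the main new ingredient of Theorem B.

**Lemma 1.** *Let $L\subset S(V)$ be a nonempty closed smooth submanifold of positive codimension. For $p\in L$ put $N_p=(T_pL)^\perp\subset V$. Let $F\in C^\infty(V\setminus\{0\})$ be positively homogeneous of degree $d\in\mathbb Z$. Suppose that $t\mapsto F(p+t\xi)$ is a polynomial for all $p\in L$ and $\xi\in N_p\setminus\mathbb Rp$. Then $F$ is a polynomial, and $F=0$ if $d<0$.*

*Proof.* The lines in question avoid the origin. Homogeneity gives $F(p+t\xi)=O(|t|^d)$ as $|t|\to\infty$. So the polynomials have degree at most $d$, and they vanish if $d<0$.

Every $y\in V$ lies in some $N_p$: let $p$ maximize $\langle y,\cdot\rangle$ on $L$. Since $\dim N_p\ge2$, the union of our lines is dense in $V$. This settles the case $d<0$.

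Let $d\ge0$ and argue by induction on $d$. We show that every directional derivative of $F$ satisfies the hypothesis, with degree $d-1$.

Fix $(p,\xi)$. Let $(p(s),\xi(s))$ be a smooth curve through it at $s=0$, with $p(s)\in L$ and $\xi(s)\in N_{p(s)}$. For small $s$, the polynomials $F(p(s)+t\xi(s))$ have degree at most $d$. By interpolation, their coefficients are smooth in $s$. Differentiating at $s=0$ shows that
$$t\mapsto\big\langle\nabla F(p+t\xi),\,p'(0)+t\xi'(0)\big\rangle$$
is a polynomial. We make two choices of curve.

- Take $p(s)=p$ and $\xi(s)=\xi+s\eta$ with $\eta\in N_p$. Then $t\,\partial_\eta F(p+t\xi)$ is a polynomial.
- Let $e\in T_pL$ be an eigenvector, with eigenvalue $\kappa$, of the shape operator of $L\subset V$ in direction $\xi$. Take $p'(0)=e$, and let $\xi(s)$ be parallel in the normal bundle. Then $\xi'(0)=-\kappa e$, so $(1-\kappa t)\,\partial_eF(p+t\xi)$ is a polynomial.

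The functions $\partial_\eta F(p+t\xi)$ and $\partial_eF(p+t\xi)$ are continuous on all of $\mathbb R$. Hence the real factors $t$ and $1-\kappa t$ divide the respective polynomials, and both functions are polynomials. The shape operator is symmetric, so the vectors $\eta$ and $e$ span $V$. This proves the claim.

By induction, all first derivatives of $F$ are polynomials. If $d=0$ they vanish, and $F$ is constant because $V\setminus\{0\}$ is connected. If $d>0$, then $F(y)=\langle\nabla F(y),y\rangle/d$ is a polynomial. ∎

## 4. Proof of Theorem B

The next lemma was proved for representations by Schwarz [S] and for foliations in [MR19]. The use of Tougeron's theorem is taken from [MR19].

**Lemma 2.** *Let $\sigma$ be a manifold submetry of $S(V)$, and let $\rho=(\rho_1,\dots,\rho_k)$ generate $\mathcal B(\sigma)$. Every smooth basic function $F$ on $V$ is a smooth function of $\rho$.*

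*Proof.* The map $\rho$ is proper, since $|v|^2$ is a polynomial in $\rho$. By Tougeron's theorem it suffices to approximate $F$ by basic polynomials in $C^l(B)$, for each $l$ and each closed ball $B$ centered at $0$.

Jackson's approximation theorem gives polynomials $Q_j$ of degree at most $2^j$ with $\sup_B|F-Q_j|=O(2^{-jN})$ for every $N$. Since $F$ is basic, averaging preserves this estimate. By (F4) we may therefore take the $Q_j$ basic. Markov's inequality gives
$$\|Q_{j+1}-Q_j\|_{C^l(B)}\le C\,2^{2lj}\sup_B|Q_{j+1}-Q_j|.$$
The right side is summable, so $Q_j\to F$ in $C^l(B)$. ∎

Let $\mathrm S(m)$ and $\mathrm P(m)$ denote parts 1 and 2 of Theorem B for $\dim X=m$. We prove both for $m=0$, and then show
$$\mathrm P(m-1)\Rightarrow\mathrm S(m)\Rightarrow\mathrm P(m)\qquad(m\ge1).$$

Suppose $m=0$. If $X$ is a point, the smooth algebras are $\mathbb R$ and the polynomial algebras are $\mathbb R[|v|^2]$. Otherwise both total spaces are $S^0$ and both maps are bijections. The statements are clear in either case.

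Now let $m\ge1$ and assume $\mathrm P(m-1)$. For $x\in X$, let $\mathcal P_x$ be the graded algebra of functions $P$ on $T_xX$ for which $P\circ\sigma_p$ is a polynomial. By (F1) and $\mathrm P(m-1)$, this algebra depends neither on $\sigma$ nor on $p\in\sigma^{-1}(x)$. Choose a finite tuple $\rho_x$ of homogeneous generators. For $P\in\mathcal P_x$ define
$$\widetilde P=P\circ\exp_x^{-1}\quad\text{on }B_\varepsilon(x),$$
with $\varepsilon$ as in (F3).

**Lemma 3.** *For every manifold submetry $\sigma:M\to X$ the following hold.*

*(a) For $P\in\mathcal P_x$, the function $\widetilde P\circ\sigma$ is smooth near $L=\sigma^{-1}(x)$.*

*(b) Every $f\in C^\infty(\sigma)$ agrees on $B_\varepsilon(x)$ with a smooth function of $\widetilde\rho_x$.*

*Proof.* (a) We may assume that $P$ is homogeneous of degree $d$. Then $P_q=P\circ\sigma_q$ belongs to $\operatorname{Sym}^d\nu_q^*$ for every $q\in L$. We show that this section is smooth.

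Fix $p\in L$. Choose short vectors $v_1,\dots,v_r\in\nu_p$ whose evaluation functionals form a basis of $(\operatorname{Sym}^d\nu_p^*)^*$. Extend them to normal fields $v_i(q)$ by (F3). Near $p$, the evaluations at the $v_i(q)$ form a smooth frame of the dual bundle. The coordinates $P_q(v_i(q))=P(\sigma_pv_i)$ are constant, so $q\mapsto P_q$ is smooth.

For short $v\in\nu_q$ we have $\widetilde P(\sigma(\exp_qv))=P_q(v)$. The normal exponential map is a local diffeomorphism along the zero section, so (a) follows.

(b) By (F2), the smooth function $f\circ\sigma\circ\exp_p$ on $\nu_p$ equals $f\circ\exp_x\circ\sigma_p$. It is therefore $\sigma_p$-basic. Lemma 2 gives $f\circ\exp_x=\Phi\circ\rho_x$ with $\Phi$ smooth. ∎

**Proof of $\mathrm S(m)$.** Let $f\in C^\infty(\sigma)$ and $x\in X$. By (b) for $\sigma$, we have $f=\Phi\circ\widetilde\rho_x$ near $x$. By (a) for $\sigma'$, the function $f\circ\sigma'$ is smooth near $\sigma'^{-1}(x)$. Since $x$ is arbitrary, $f\in C^\infty(\sigma')$. The reverse inclusion follows by symmetry.

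**Proof of $\mathrm P(m)$.** Let $M=S(V)$ and $M'=S(V')$. Let $f$ be a function on $CX$ such that $F=f\circ\sigma$ is a homogeneous polynomial of degree $d$. Then $F'=f\circ\sigma'$ is positively homogeneous of degree $d$. By $\mathrm S(m)$ it is smooth on $V'\setminus\{0\}$.

Take any fiber $L'\subset S(V')$. It has positive codimension because $m\ge1$. Let $q\in L'$, and let $w\in\nu_q$ be a unit vector. Choose $p\in S(V)$ and $v\in\nu_p$ with $\sigma(p)=\sigma'(q)$ and $\sigma_pv=\sigma'_qw$. By (F2) and homogeneity,
$$F'(aq+bw)=F(ap+bv)\qquad\text{for all }(a,b)\ne(0,0).$$
Since $N_q=\mathbb Rq\oplus\nu_q$, every line considered in Lemma 1 lies in such a plane. Hence $F'$ is a polynomial. The reverse inclusion again follows by symmetry.

This completes the induction and proves Theorem B. ∎

In particular, Lemma 3 holds in all dimensions.

## 5. Basic mean curvature

From now on $M$ is closed. If $L$ is a fiber of a manifold submetry, then the squared distance $d_L^2$ is basic, and it is smooth near $L$. Cutoff functions of $d_L^2$ therefore belong to $C^\infty(\sigma)$. They separate the fibers and provide smooth basic partitions of unity.

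For a smooth function $u$ and a point $p$ of a submanifold $L$, we have
$$\Delta u(p)=\Delta_L(u|_L)(p)+\operatorname{tr}\big(\operatorname{Hess}_pu|_{\nu_p}\big)-\langle\nabla u(p),H_p\rangle.\tag{1}$$

**Lemma 4.** *A manifold submetry $\sigma:M\to X$ has basic mean curvature if and only if $\Delta$ preserves $C^\infty(\sigma)$. Suppose this holds and $\dim X\ge1$. Then for any $p,q$ in any fiber $L=\sigma^{-1}(x)$:*

*(a) $\sigma_pH_p=\sigma_qH_q$;*

*(b) $\sigma_p$ and $\sigma_q$ push the uniform probability measures on $S(\nu_p)$ and $S(\nu_q)$ to the same measure on $\Sigma_x$.*

*Proof.* We may assume $m=\dim X\ge1$.

Suppose the mean curvature is basic, and first let $T_xX\cong\mathbb R^m$. Then $\sigma_p$ is injective. Indeed, given $z$, fix $w$ with $\sigma_pw=-z$. Any $v$ with $\sigma_pv=z$ satisfies $|v|=|w|=|z|$ and $|v-w|\ge2|z|$, so $v=-w$. An injective submetry is an isometry, so $\sigma_p$ is a linear isometry and $L$ has codimension $m$. By (F1) every fiber has codimension at least $m$, so $L$ has maximal dimension.

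For $u=f\circ\sigma$ smooth and an orthonormal basis $z_i$ of $T_xX$, formula (1) becomes
$$\Delta u(p)=\sum_i\frac{d^2}{dt^2}\Big|_0f(\exp_xtz_i)-\frac d{dt}\Big|_0f\big(\exp_x(t\,\sigma_pH_p)\big).$$
This is independent of $p\in L$. Such points $x$ are dense. Since $\sigma$ is a submetry, any pair of points in one fiber is a limit of pairs lying in these fibers. By continuity, $\Delta u$ is basic.

Conversely, suppose that $\Delta$ preserves $C^\infty(\sigma)$. We prove (a), which implies that the mean curvature is basic, and then (b). Let $c$ be the codimension of $L$.

(a) Put $\psi=d_L^2/2$. Using a cutoff, we see that $\Delta\psi$ is basic near $L$. In Fermi coordinates, $\nabla\psi$ is the radial field $v$, and the volume density is $1-\langle H_p,v\rangle+O(|v|^2)$. Hence
$$\Delta\psi(\exp_pv)=c-\langle H_p,v\rangle+O(|v|^2).$$
Define $\ell(z)=-\frac d{dt}\big|_{0^+}\Delta\psi(\exp_xtz)$ on $T_xX$. Then $\ell(\sigma_pv)=\langle H_p,v\rangle$ for all $p\in L$. The function $2\langle H_p,v\rangle-|v|^2$ has its unique maximum at $H_p$. So $\sigma_pH_p$ is the unique maximum point of $2\ell(z)-|z|^2$, and is independent of $p$.

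(b) Let $P\in\mathcal P_x$ be homogeneous of degree $d\ge2$, and put $P_p=P\circ\sigma_p$. By Lemma 3, $\widetilde P\circ\sigma$ is smooth near $L$. Its Taylor series at $p$ begins with $P_p$ composed with the orthogonal projection onto $\nu_p$. Therefore, for $v\in\nu_p$,
$$\Delta(\widetilde P\circ\sigma)(\exp_ptv)=t^{d-2}(\Delta_{\nu_p}P_p)(v)+O(t^{d-1}).$$
The left side depends only on $t$ and $\sigma_pv$. Hence there is $DP\in\mathcal P_x$, independent of $p$, with $\Delta_{\nu_p}P_p=(DP)\circ\sigma_p$.

The mean of a homogeneous polynomial $Q$ over the unit sphere of $\mathbb R^c$ is zero in odd degree. In degree $2j$ it equals $\Delta^jQ/\Delta^j|v|^{2j}$. Thus the mean of $P_p$ is independent of $p$, for every $P\in\mathcal P_x$. By (F4) and Stone–Weierstrass, $\mathcal P_x$ restricts to a dense subalgebra of $C(\Sigma_x)$. This proves (b). ∎

## 6. From algebras to submetries

We prove Theorem A(1). Let $A$ be a Laplacian algebra, and let $\mathcal C$ be the algebra of continuous functions that are constant on its level sets.

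### Step 1. The closure of $A$

Let $W$ be the $L^2$-closure of $A$, and $\overline A$ its $C^\infty$-closure. The compact self-adjoint operator $R=(1-\Delta)^{-1}$ preserves $A$, and hence $W$. So $W$ has an orthonormal basis of eigenfunctions of $\Delta$.

Suppose $e\in W$ and $\Delta e=-\lambda e$. Choose $a_j\in A$ with $a_j\to e$ in $L^2$. For each $N$, the elements $(1+\lambda)^NR^Na_j$ of $A$ converge to $e$ in the Sobolev norm of order $2N$. Thus $e\in\overline A$. Eigenfunction expansions of smooth functions converge in $C^\infty$. It follows that $\overline A=W\cap C^\infty(M)$, and that $\overline A$ is the closed span of the eigenfunctions it contains.

As in [LMR], the Stone–Weierstrass theorem shows that $\mathcal C$ is the uniform closure of $A$. In particular $\mathcal C\subset W$. Consequently
$$\overline A=\mathcal C\cap C^\infty(M),\qquad e^{t\Delta}\mathcal C\subset\overline A\quad(t>0).\tag{2}$$
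We now replace $A$ by $\overline A$. This algebra has the same level sets, and is closed under $\Delta$ and $\Gamma$.

### Step 2. The level sets are equidistant

Fix a level set $L$ and $\delta>0$. By compactness, some finite sum of squares $a\in A$ vanishes on $L$ and is at least $1$ outside the $\delta$-neighborhood of $L$. Put $\varphi=\max(0,1-a)\in\mathcal C$. Varadhan's formula gives
$$\lim_{t\to0}\,-4t\log(e^{t\Delta}\varphi)(y)=d(y,\{\varphi>0\})^2.$$
By (2), this function of $y$ is constant on level sets. Letting $\delta\to0$ gives $d_L\in\mathcal C$.

Thus the level sets are equidistant, and the projection $\sigma$ onto the space of level sets is a submetry. Steps 3–5 show that each level set $L$ is a smooth submanifold.

### Step 3. A smooth submanifold containing $L$

We use a local version of the Jordan algebra of quadratic basic polynomials [MR20, §9]. Let
$$I=\{a\in A: da=0\text{ at all points of }L\}.$$
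Since $\Gamma(a,a)$ is constant on $L$, an element $a\in A$ belongs to $I$ as soon as $da$ vanishes at one point of $L$.

For $a\in I$ and $p\in L$, let $h_a(p)$ be the Hessian, viewed as a symmetric endomorphism of $T_pM$. For $a,b\in I$, differentiation gives
$$\Gamma(a,b)\in I,\qquad h_{\Gamma(a,b)}=h_ah_b+h_bh_a\quad\text{on }L.$$
Define $a_1=a$ and $a_{j+1}=\frac12\Gamma(a,a_j)$. Then $h_{a_j}=h_a^j$, so $\operatorname{tr}h_a^j=\Delta a_j$ is constant on $L$ for every $j\ge1$. Hence the eigenvalues of $h_a$, and in particular its rank, are constant on all of $L$.

Choose $a\in I$ for which this rank $c$ is maximal, and put $E_p=\ker h_a(p)$. For $b\in I$, the element $\Gamma(a,a)+\Gamma(b,b)$ has Hessian $2(h_a^2+h_b^2)$, with kernel $\ker h_a\cap\ker h_b$. By maximality, $h_b(p)$ vanishes on $E_p$.

Thus the linear map $b\mapsto\operatorname{Hess}_pb|_{E_p\times E_p}$ on $A$ vanishes whenever $\nabla b(p)=0$. It therefore factors through $b\mapsto\nabla b(p)$, which has finite-dimensional image. So there is a constant $C_p$ with
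$$|\operatorname{Hess}_pb(v,v)|\le C_p\,|\nabla b(p)|\,|v|^2\qquad(b\in A,\ v\in E_p).\tag{3}$$

Fix $p_0\in L$. Choose smooth vector fields $Y_1,\dots,Y_c$ whose values at $p_0$ form a basis of $E_{p_0}^\perp$. The functions $Y_ia$ vanish on $L$, and their gradients at $p\in L$ are $h_a(p)Y_i\in E_p^\perp$. These gradients are independent at $p_0$. So, for a small neighborhood $U$ of $p_0$, the set
$$N=\{y\in U:Y_1a(y)=\dots=Y_ca(y)=0\}$$
is a smooth submanifold of codimension $c$. It contains $L\cap U$, and $T_pN=E_p$ for every $p\in L\cap U$.

### Step 4. Every blow-up of $L$ at $p\in L\cap U$ equals $E_p$

Let $\varepsilon_j\to0$. After passing to a subsequence, the rescalings of $L$ by $\varepsilon_j^{-1}$ in normal coordinates at $p$ converge to a closed set $K\subset T_pM$. Then
$$\varepsilon_j^{-1}d_L(\exp_p\varepsilon_jv)\to d_K(v)$$
locally uniformly in $v$. We have $0\in K\subset E_p$, because $L\cap U\subset N$.

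By Step 2, $f_j=e^{-d_L^2/\varepsilon_j^2}$ belongs to $\mathcal C$. Define
$$u_j(t,v)=\big(e^{\varepsilon_j^2t\Delta}f_j\big)(\exp_p\varepsilon_jv).$$
Let $u$ be the Euclidean heat evolution of $e^{-d_K^2}$ on $T_pM$. We claim that $u_j\to u$ in $C^\infty_{\rm loc}((0,\infty)\times T_pM)$.

By the short-time expansion of the heat kernel, the rescaled kernels converge locally uniformly to the Euclidean kernel. All these kernels have total mass one, so no mass escapes to infinity. Since $0\le f_j\le1$, it follows that $u_j\to u$ pointwise. The $u_j$ are uniformly bounded solutions of the heat equations of metrics that converge smoothly on compact sets to the Euclidean metric. Interior parabolic estimates now give the claim.

By (2), inequality (3) applies to $e^{\varepsilon_j^2t\Delta}f_j$. After rescaling it reads
$$|\operatorname{Hess}_0u_j(t,\cdot)(v,v)|\le C_p\,\varepsilon_j\,|\nabla u_j(t,0)|\,|v|^2\qquad(v\in E_p).$$
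Therefore $\operatorname{Hess}_0u(t,\cdot)$ vanishes on $E_p\times E_p$ for every $t>0$.

For $v'\in E_p$ and $v''\in E_p^\perp$, we have $d_K(v'+v'')^2=d_K(v')^2+|v''|^2$. Hence
$$u(t,v'+v'')=w(t,v')\,z(t,v''),$$
where $z>0$ and $w$ is the heat evolution on $E_p$ of $e^{-d_K^2}|_{E_p}$. The vanishing of the Hessian gives
$$\partial_tw(t,0)=\Delta_{E_p}w(t,0)=0.$$
So $w(t,0)=w(0,0)=1$ for all $t$. But $w(t,0)$ is a Gaussian average over $E_p$ of the continuous function $e^{-d_K^2}\le1$. This function is therefore identically $1$ on $E_p$, which means $K=E_p$.

Since the sequence $\varepsilon_j$ was arbitrary, every smooth curve $\gamma$ in $N$ with $\gamma(0)\in L$ satisfies
$$d_L(\gamma(s))=o(s)\qquad(s\to0^+).\tag{4}$$

### Step 5. $L$ coincides with $N$ near $p_0$

Suppose not. Choose $y\in N\setminus L$ so close to $p_0$ that there is a shortest unit-speed geodesic $\gamma$ of $N$ from $L\cap U$ to $y$. The distance in $N$ from $\gamma(s)$ to $L\cap U$ equals $s$.

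Near $\gamma(0)$, the set $L$ lies in $N$, and the intrinsic distance of $N$ is at most twice the distance in $M$. Thus $d_L(\gamma(s))\ge s/2$ for small $s$. This contradicts (4).

So $L$ is a smooth embedded submanifold. Its codimension is the number $c$ from Step 3, which is the same at every point of $L$. Hence $\sigma$ is a manifold submetry. By (2), $\overline A=C^\infty(\sigma)$. By Lemma 4, the mean curvature is basic. This proves Theorem A(1). ∎

## 7. From submetries to algebras

Let $\sigma:M\to X$ have basic mean curvature. We may assume that $X$ is not a point.

### Proof of Theorem A(2)

The algebra $C^\infty(\sigma)$ is closed and separates the fibers. By Lemma 4 it is preserved by $\Delta$. It remains to show that a smooth function $u$ is basic whenever $f=u-\Delta u$ is basic. We use the maximum principle with doubled variables.

Let $(p,q)$ maximize $u(p)-u(q)$ on the compact set $\{\sigma(p)=\sigma(q)\}$. Let $L=\sigma^{-1}(x)$ be their common fiber. We compare the three terms of (1) at $p$ and at $q$.

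First, $p$ maximizes and $q$ minimizes $u|_L$. So
$$\Delta_Lu(p)\le0\le\Delta_Lu(q).$$

Next, suppose $\sigma_pv=\sigma_qw$. By (F2), the function $t\mapsto u(\exp_ptv)-u(\exp_qtw)$ has a maximum at $t=0$. Thus
$$\langle\nabla u(p),v\rangle=\langle\nabla u(q),w\rangle,\qquad\operatorname{Hess}_pu(v,v)\le\operatorname{Hess}_qu(w,w).\tag{5}$$
By Lemma 4(a), we may take $v=H_p$ and $w=H_q$. So the mean curvature terms in (1) agree.

Finally, define a bounded upper semicontinuous function on $\Sigma_x$ by
$$g(z)=\max\{\operatorname{Hess}_pu(v,v):\sigma_pv=z\}.$$
For unit normal vectors we have $\operatorname{Hess}_pu(v,v)\le g(\sigma_pv)$ by definition, and $g(\sigma_qw)\le\operatorname{Hess}_qu(w,w)$ by (5). Average over the unit spheres and use Lemma 4(b). Since $\dim\nu_p=\dim\nu_q$, we obtain
$$\operatorname{tr}(\operatorname{Hess}_pu|_{\nu_p})\le\operatorname{tr}(\operatorname{Hess}_qu|_{\nu_q}).$$

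Altogether $\Delta u(p)\le\Delta u(q)$. Since $f(p)=f(q)$,
$$u(p)-u(q)=\Delta u(p)-\Delta u(q)\le0.$$
The maximum is therefore zero, and $u$ is basic. ∎

### Proof of Theorem A(3)

By Lemma 3 and compactness, there are finitely many balls $B_\alpha$ covering $X$, with centers $x_\alpha$, and tuples $r_\alpha$ of elements of $C^\infty(\sigma)$ with the following property. Every $f\in C^\infty(\sigma)$ equals $\Phi_\alpha(r_\alpha)$ on $B_\alpha$, for some smooth $\Phi_\alpha$. The tuple $r_\alpha$ is obtained by multiplying $\widetilde\rho_{x_\alpha}$ by a basic cutoff.

Take a smooth basic partition of unity $\theta_\alpha$ subordinate to this cover. Then $f=\sum\theta_\alpha\Phi_\alpha(r_\alpha)$. Let $\tau:M\to\mathbb R^k$ have as components all the $\theta_\alpha$ and $r_\alpha$. We have shown that
$$\tau^*:C^\infty(\mathbb R^k)\to C^\infty(\sigma)$$
is surjective. It is a continuous linear map of Fréchet spaces, so it is open.

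By A(2) and Step 1, we can approximate $\tau$ in $C^\infty$ by maps $\tau'$ whose components are finite sums of basic eigenfunctions. Fix a bounded open ball $B\supset\tau(M)$. By openness, for $\tau'$ close enough to $\tau$ we have
$$\tau'=(\mathrm{id}+\Psi)\circ\tau,$$
where $\Psi$ is smooth and $\|d\Psi\|\le\frac12$ on $B$.

The map $\mathrm{id}+\Psi$ is a diffeomorphism from $B$ onto an open set. Its inverse agrees near the compact set $\tau'(M)$ with a smooth map defined on $\mathbb R^k$. So $\tau$ is a smooth function of $\tau'$. The finitely many eigenfunctions occurring in $\tau'$ have the required property. ∎

## 8. Consequences

### Proof of Corollary C

By Theorem B, an isometry $X\to X'$ induces an algebra isomorphism. It preserves $\Gamma$, because for $\dim X\geq 1$
$$|\nabla(f\circ\sigma)|(p)=\max_{z\in\Sigma_x}\frac d{dt}\Big|_{0^+}f(\exp_xtz),\qquad x=\sigma(p),$$
and the right side is intrinsic to $X$. Different isometries give different isomorphisms, since the algebras separate points.

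Conversely, every algebra homomorphism $C^\infty(\sigma)\to\mathbb R$ is evaluation at a point of $X$. Otherwise its kernel would have no common zero. By compactness it would then contain a positive sum of squares, which is invertible. Hence every algebra isomorphism is the pullback by a bijection $X\to X'$.

It remains to check that $\Gamma$ determines the distance:
$$d(x,y)=\sup\{f(x)-f(y):f\in C^\infty(\sigma),\ \Gamma(f,f)\le1\}.$$
The supremum is clearly at most $d(x,y)$. For the reverse inequality, let $L=\sigma^{-1}(y)$, and choose $\kappa\ge0$ with $\operatorname{Ric}\ge-\kappa$. By (2), the function $e^{-\kappa t}e^{t\Delta}d_L$ is smooth and basic. It is $1$-Lipschitz by the standard gradient estimate for the heat semigroup. It converges uniformly to $d_L$ as $t\to0$. ∎

### The earlier correspondences

Let $M$ be compact homogeneous, with eigenspaces $E_\lambda$. A $\Delta$-invariant subalgebra $A\subset\mathbb R[M]$ equals $\bigoplus_\lambda(A\cap E_\lambda)$, so it is Laplacian in our sense. Projection onto $E_\lambda$ maps $\overline A$ into the finite-dimensional space $A\cap E_\lambda$. Hence $\overline A\cap\mathbb R[M]=A$. Conversely, by Step 1, each closed Laplacian algebra is the closure of its intersection with $\mathbb R[M]$. Thus Theorem A specializes to the correspondence of [LMR], including maximality.

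For $M=S(V)$ with $\dim V\ge2$, decompose polynomials into spherical harmonics. Restriction to the sphere then identifies the Laplacian algebras of [MR20] with the $\Delta$-invariant subalgebras of $\mathbb R[M]$. Mean curvature is always basic on spheres [MR20, Proposition 17]. So Theorem A also gives the correspondence of [MR20] and the maximality theorem of [MR23].

### Finite generation

Question 2 of [LMR] asks whether every $\Delta$-invariant subalgebra $A\subset\mathbb R[M]$ is finitely generated. The answer is yes, by a direct application of a theorem of Hashimoto [Ha]: over a Noetherian base ring, a pure subalgebra of a finitely generated algebra is finitely generated.

Indeed, as observed in [LMR], we have $\mathbb R[M]=A\oplus A^\perp$ for the $L^2$ inner product. The complement $A^\perp$ is an $A$-module, since $\langle ag,b\rangle=\langle g,ab\rangle=0$ for $a,b\in A$ and $g\in A^\perp$. So $A$ is a direct summand of $\mathbb R[M]$ as an $A$-module, and is therefore pure.

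## References

[AL] M. Alexandrino, A. Lytchak, *On smoothness of isometries between orbit spaces*, arXiv:1107.2563.

[AR] M. Alexandrino, M. Radeschi, *Isometries between leaf spaces*, Geom. Dedicata 174 (2015).

[BGP] Yu. Burago, M. Gromov, G. Perelman, *A. D. Alexandrov spaces with curvature bounded below*, Russian Math. Surveys 47 (1992).

[Ha] M. Hashimoto, *A pure subalgebra of a finitely generated algebra is finitely generated*, Proc. Amer. Math. Soc. 133 (2005).

[Hs] E. Hsu, *Stochastic Analysis on Manifolds*, Amer. Math. Soc., 2002.

[KL] V. Kapovitch, A. Lytchak, *The structure of submetries*, Geom. Topol. 26 (2022); arXiv:2007.01325.

[LMR] S. Lin, R. Mendes, M. Radeschi, *Manifold submetries from compact homogeneous spaces*, arXiv:2512.16606.

[LR] A. Lytchak, M. Radeschi, *Algebraic nature of singular Riemannian foliations in spheres*, J. Reine Angew. Math. 744 (2018).

[MR19] R. Mendes, M. Radeschi, *A slice theorem for singular Riemannian foliations, with applications*, Trans. Amer. Math. Soc. 371 (2019).

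[MR20] R. Mendes, M. Radeschi, *Laplacian algebras, manifold submetries and the Inverse Invariant Theory Problem*, Geom. Funct. Anal. 30 (2020); arXiv:1908.05796. Numbering follows the arXiv version.

[MR23] R. Mendes, M. Radeschi, *Maximality of Laplacian algebras, with applications to Invariant Theory*, Ann. Mat. Pura Appl. 202 (2023); arXiv:2012.07914.

[S] G. Schwarz, *Smooth functions invariant under the action of a compact Lie group*, Topology 14 (1975), 63–68.

[T] J.-C. Tougeron, *Fonctions composées différentiables: cas algébrique*, Ann. Inst. Fourier 30, no. 4 (1980), 51–74.
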